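\documentclass[12pt]{article}
\usepackage{amsfonts,amsmath,amsthm,fullpage}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\dE}{\mathbb{E}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\ep}{\varepsilon}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\moy}[1]{\left\langle #1\right\rangle}

\begin{document}

\title{The volume exponent and the onset of chaos\\ for directed polymers in a random environment}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

The mathematical study of directed polymers in a random environment goes back
to Imbrie and Spencer \cite{IS}. This paper deals with the version with
Gaussian steps considered by Petermann \cite{Pet} and Mejane \cite{Mej}.
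The reference walk $(S_k)_{k\ge0}$ in $\R^d$ has $S_0=0$ and independent
standard Gaussian increments, and its expectation is written $\dE$. The
environment, with law $P$ and expectation $E$, is a centred Gaussian field
such that
$$E\big(g(i,x)g(j,y)\big)=\delta_{ij}\,\Gamma(x-y).$$
We assume that $\Gamma$ is smooth and nonnegative, that $\Gamma(0)=1$, and that
$\Gamma(x)=0$ for $|x|>r_0$. For $\beta>0$, put
$$H_g(S)=\beta\sum_{k=1}^n g(k,S_k),\qquad Z_n=\dE\, e^{H_g(S)},\qquad
\moy{f}=\frac1{Z_n}\dE\big(f(S)e^{H_g(S)}\big),$$
and let $\sigma_n^2=\Var(\log Z_n)$. The volume exponent of Piza \cite{Piz} is
$$\xi=\inf\Big\{\alpha>0:\ \big\langle\ind_{\max_{k\le n}|S_k|\le n^\alpha}
\big\rangle\to1\ \text{in $P$-probability}\Big\}.$$
Mejane proved that $\xi\le 3/4$. We shall see that the difference $3/4-\xi$
measures exactly how fragile the polymer is when its environment is perturbed.

Let $g'$ be an independent copy of $g$, and set
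$g^\ep=\sqrt{1-\ep^2}\,g+\ep g'$ for $0\le\ep\le1$. Denote by $\mu_k$ and
$\mu_k^\ep$ the laws of $S_k$ under the Gibbs measures of length $n$ in $g$ and
in $g^\ep$. We compare them through their distance and their overlap,
$$D_n(\ep)=\frac1n\sum_{k=1}^nE\|\mu_k-\mu_k^\ep\|,\qquad
R_n(\ep)=\frac1n\sum_{k=1}^nE\,\Gamma(\mu_k,\mu_k^\ep),$$
where $\|\mu-\nu\|=\sup_A|\mu(A)-\nu(A)|$ and
$\Gamma(\mu,\nu)=\iint\Gamma(x-y)\mu(dx)\nu(dy)$. The scaling theory of
disorder chaos \cite{Zha,FV,Mez,FH} predicts that the two polymers part when
$\ep$ reaches
$$\ep_n=\frac{\sigma_n}{\sqrt n}.$$
Below this threshold it predicts a response proportional to $\ep/\ep_n$ (see
\cite{KB} for this ``weak chaos'' law in spin glasses).

Chatterjee \cite{Cha} showed that the overlap is small when $\ep\gg\ep_n$.
The difficulty is to prove stability below $\ep_n$. Ganguly and Hammond
\cite{GH1,GH2} did so for Brownian last passage percolation, an integrable model
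in dimension $1+1$ for which $\ep_n\approx n^{-1/6}$. For lattice last passage
percolation in any dimension, Ahlberg, Deijfen and Sfragara \cite{ADS} proved
that the passage time is stable below the corresponding threshold, and
conjectured that the geodesics keep a macroscopic overlap there. We know of no
result of the latter kind for a non-integrable polymer, or in dimension
$d\ge2$.

Our main result establishes the prediction for the present model in every
dimension, up to a factor $n^{o(1)}$. It concerns the localized phase, defined
by
\begin{equation}\label{vsd}
p(\beta):=\lim_{n\to\infty}\frac1nE\log Z_n<\frac{\beta^2}2 .
\end{equation}
Under (\ref{vsd}), for all large $n$ and all $\ep\in[0,1]$,
\begin{equation}\label{main}
c\,\min\Big(1,\frac{\ep}{\ep_n}\Big)\ \le\ D_n(\ep)\ \le\
e^{C\sqrt{\log n}}\,\frac{\ep}{\ep_n}.
\end{equation}
The upper bound holds for every $\beta>0$. It follows that, under
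(\ref{vsd}), the chaos exponent is given by
\begin{equation}\label{exponent}
\sup\big\{a\ge0:\ R_n(n^{-a})\to0\big\}=2\Big(\frac34-\xi\Big).
\end{equation}
No hypothesis is made on the existence or the value of any exponent. The
Kardar--Parisi--Zhang value $\xi=2/3$ for $d=1$ corresponds to the chaos
exponent $1/6$.

The limit in (\ref{vsd}) exists by superadditivity. The condition holds in
every dimension for large $\beta$: splitting $Z_n$ according to the unit cubes
visited gives $EZ_n^{1/2}\le(C\,Ee^{\beta\sup_{[0,1]^d}g(1,\cdot)/2})^n$, whence
$p(\beta)\le\beta^2/4+O(\beta)$. We do not determine $\xi$. Our proof uses the
Gaussian steps in an essential way, so it does not settle the conjecture of
\cite{ADS} on the lattice.

The proof rests on an estimate for the free energy gap between the polymer and
the paths which avoid it during a given time interval. The tail of this gap is
log-concave. To show that the gap is rarely small, it is therefore enough to
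show that it is large with a \emph{polynomially small} probability. The
argument is divided as follows.
\begin{itemize}
\item In Section 2 we prove the log-concavity, and we compare $\sigma_n$ with
the fluctuations produced by a time interval.
\item In Section 3 we bound the probability that two polymers in the same
environment avoid each other during such an interval.
\item In Section 4 we pass to two different environments and prove
(\ref{main}).
\item In Section 5 we deduce (\ref{exponent}).
\end{itemize}

\section{Preliminary: Log-concavity and concentration}

The constants $c,C,K$ depend only on $d,\beta,\Gamma$, and $n$ is always larger
than such a constant. Given $g$, let $S$ and $S'$ be independent samples of the
Gibbs measure. Let $\ee$ be a standard exponential variable independent of
everything else. We write $\bP$ and $\bE$ for the joint law of all these
variables. We often use that, for deterministic $a_k\in\R^d$, the
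\emph{sheared} field $g(k,\cdot+a_k)$ has the same law as $g$.

We regard $g$ as a Gaussian vector in the separable Banach space of continuous
functions on $\{1,\dots,n\}\times\R^d$ which are $o(|x|)$ at infinity. The
following classical facts will be used.
\begin{itemize}
\item \emph{Pr\'ekopa's theorem} \cite{Pre,Bor}. If $\Psi(g,x,s)\ge0$ is jointly
log-concave, with $x$ and $s$ finite-dimensional, then
$s\mapsto E\int\Psi(g,x,s)dx$ is log-concave.
\item \emph{Ehrhard's inequality} \cite{Ehr}. If $X$ is a continuous convex
function of a Gaussian vector, then $s\mapsto\Phi^{-1}(P(X\le s))$ is concave,
where $\Phi$ is the standard normal distribution function.
\item \emph{Kahane's inequality} \cite{Kah}. Let $X,\tilde X$ be continuous
centred Gaussian fields of bounded variance, the covariance of $X$ being
pointwise at least that of $\tilde X$. For a finite measure $m$ and a bounded
concave function $\psi$ on $\R_+$,
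$$E\psi\Big(\int e^{X-\frac12EX^2}dm\Big)\le
E\psi\Big(\int e^{\tilde X-\frac12E\tilde X^2}dm\Big).$$
\item A symmetric log-concave law on $\R$ with variance $v$ has a density
bounded by $v^{-1/2}$, and gives mass at most $Ce^{-cu}$ to
$\{|x|>u\sqrt v\}$.
\item \emph{Chatterjee's formula} \cite{Cha}. The function
$\rho\mapsto R_n(\sqrt{1-\rho^2})$ is a power series with nonnegative
coefficients on $[0,1]$, and its integral is $\sigma_n^2/(\beta^2n)$. In
particular,
\begin{equation}\label{chatterjee}
\beta^2R_n(1)\le\ep_n^2\le\beta^2,\qquad
R_n(\ep)\le\frac{2\ep_n^2}{\beta^2\ep^2}.
\end{equation}
\end{itemize}

\subsection{The environment seen from the polymer}

The law of $(S_1,\dots,S_n)$ under $\dE$ has a density proportional to
$e^{-Q}$, with $Q(x)=\frac12\sum_k|x_k-x_{k-1}|^2$. The next lemma holds for any
positive definite quadratic form $Q$, and so applies to bridges as well. For a
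set $\cD\subset(\R^d)^n$ of positive measure, define
$$A_\cD=\bP(S'-S\in\cD\mid g,S).$$

\begin{lem}\label{logconcave}
Under $\bP$, the law of $S$ is log-concave. The functions
$$s\mapsto\bP(\log Z_n-\log\ee>s)\qquad\text{and}\qquad
s\mapsto\bP(-\log(\ee A_\cD)>s)$$
are log-concave too.
\end{lem}

\begin{proof}
For an environment $G$ and a path $x$, let
$$\Xi_\cD(G,x)=\log\int_\cD e^{H_G(y)-H_G(0)-Q(x+y)+Q(x)}\,dy,$$
and write $\Xi$ when $\cD$ is the whole space. Since $Q$ is quadratic, the
exponent is affine in $(G,x)$. Hence $\Xi_\cD$ is jointly convex.

The Gibbs density at $x$ is $e^{-\Xi(G,x)}$, where
$G(k,\cdot)=g(k,\cdot+x_k)$. Take now $G(k,\cdot)=g(k,\cdot+S_k)$. By shear
invariance, $(G,S)$ has law $e^{-\Xi(G,x)}P(dG)dx$. If
$U=\Xi(G,S)-\log\ee$, then $(G,S,U)$ has law
$$\exp\big(-u-e^{\Xi(G,x)-u}\big)\,P(dG)\,dx\,du,$$
and this density is jointly log-concave. Moreover
$$\log Z_n-\log\ee=U+H_G(0)-Q(S)+\text{const},\qquad
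-\log(\ee A_\cD)=U-\Xi_\cD(G,S)$$
are concave functions of $(G,S,U)$. All three assertions follow from
Pr\'ekopa's theorem.
\end{proof}

The first assertion is analogous to the log-concavity of Chernoff's density
\cite{BW}. We combine it with the Girsanov argument of \cite{Mej}.

\begin{cor}\label{width}
Each coordinate $S_k^i$, $k\le n$, has a symmetric log-concave law under $\bP$,
and
$$k\le\bE(S_k^i)^2\le Ck(1+\sigma_n).$$
Furthermore $R_n(1)\to0$ and $\sigma_n\ge c$.
\end{cor}

\begin{proof}
Symmetry holds because $\Gamma$ is even. Translating the walk gives
$$\big\langle e^{\lambda S_k^i}\big\rangle=e^{k\lambda^2/2}Z_n^\lambda/Z_n,$$
where $Z_n^\lambda$ is the partition function in a sheared environment. By
Jensen's inequality $\bE e^{\lambda S_k^i}\ge e^{k\lambda^2/2}$, and letting
$\lambda\to0$ gives the lower bound. Next take $r=6\sqrt{k(1+\sigma_n)}$ and
$\lambda=r/k$. Then
$\langle\ind_{S_k^i>r}\rangle\le e^{-18(1+\sigma_n)}Z_n^\lambda/Z_n$, so that
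$\bP(S_k^i>r)\le e^{-9}+4/81<1/8$ by Chebyshev's inequality. The bound on the
density now yields $\bE(S_k^i)^2\le8r^2$.

Let $\tilde S$ be an independent copy of $S$ under $\bP$, so that
$nR_n(1)=\sum_k\bE\Gamma(S_k-\tilde S_k)$. The $k$-th term is at most
$2r_0/\sqrt k$, hence $R_n(1)\to0$. If $\sigma_n\le1$, then $\bE|S_1|^2\le C$.
Covering a large ball by finitely many small ones, we see that the first term
is then at least $c$. Thus $\sigma_n\ge c$ by (\ref{chatterjee}).
\end{proof}

We turn to bridges. For $\ell\ge1$ let
$$B_\ell=\log\dE\Big(e^{\beta\sum_{k=1}^\ell g(k,S_k)}\,\Big|\,S_{\ell+1}=0\Big),
\qquad \hat B_\ell=B_\ell-\log\ee,\qquad T_\ell(s)=\bP(\hat B_\ell>s).$$
The function $T_\ell$ is log-concave by Lemma \ref{logconcave}. Let $f_\ell$ be
the increasing bijection of $\R$ which maps the standard normal law to the law
of $\hat B_\ell$. We measure the fluctuations of the bridge by
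$$\delta_\ell=f_\ell(1)-f_\ell(0).$$
The use of Ehrhard's inequality in the next lemma follows Paouris and Valettas
\cite{PV}.

\begin{lem}\label{bridge}
The function $f_\ell$ is convex, $c\le\delta_\ell\le C\sqrt\ell$, and for
$u\ge0$,
$$P\big(B_\ell>f_\ell(0)+u\delta_\ell\big)\le2^{1-u},\qquad
E\big(B_\ell-f_\ell(0)\big)^2\le C\delta_\ell^2 .$$
\end{lem}

\begin{proof}
The Gumbel variable $-\log\ee$ is a limit in law of normalized maxima of
Gaussian variables. The conclusion of Ehrhard's inequality passes to this
limit, so $-\log\ee$ is a convex function of a standard normal variable. Since
$B_\ell$ is convex in $g$, a second application shows that $f_\ell^{-1}$ is
concave.

The density of $\hat B_\ell$ is at most $1/e$, and its variance is at most
$C\ell$ by the Gaussian Poincar\'e inequality. This gives the bounds on
$\delta_\ell$. As $T_\ell(f_\ell(0))=1/2$ and $T_\ell(f_\ell(1))<1/4$,
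log-concavity gives $T_\ell(f_\ell(0)+u\delta_\ell)\le2^{-u}$. Convexity gives
$f_\ell(x)\ge f_\ell(0)+\delta_\ell x$ for $x\le0$. Hence
$\bE(\hat B_\ell-f_\ell(0))^2\le C\delta_\ell^2$. We return to $B_\ell$ by using
$\bP(\ee\le1)>1/2$ and $\delta_\ell\ge c$.
\end{proof}

\subsection{The fluctuations due to a time interval}

Fix an interval $I=\{a+1,\dots,a+\ell\}\subset\{1,\dots,n\}$. Let $Z^I$ and
$m^I$ be the partition function and the Gibbs measure obtained by deleting the
times of $I$ from $H_g$. Let $\nu$ be the law of $(S_a,S_{a+\ell+1})$ under
$m^I$; when $a+\ell=n$, the walk makes one more free step. Then
$$W:=\frac{Z_n}{Z^I}=\int_{\R^{2d}}e^{b(z)}\nu(dz),\qquad
b(z)=\log\dE\Big(e^{\beta\sum_{k\in I}g(k,S_k)}\,\Big|\,(S_a,S_{a+\ell+1})=z\Big).$$
The field $b$ is independent of $m^I$, and by shear invariance each $b(z)$ has
the law of $B_\ell$. Let $M$ be the maximum of $b$ over the
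$N=(2n^2+1)^{2d}$ integer points of $[-n^2,n^2]^{2d}$.

\begin{prop}\label{window}
We have $P(\log W>M+d)\le e^{-n}$, and
\begin{equation}\label{delta}
\delta_\ell\ge\frac{c\,\ep_n\sqrt\ell}{\log n}\qquad(1\le\ell\le n).
\end{equation}
\end{prop}

\begin{proof}
The density of the bridge with endpoints $z$, multiplied by $e^{|z|^2/2}$, is
log-convex in $z$. Thus $b(z)+|z|^2/2$ is convex. Writing $z$ as a barycentre of
the vertices of a unit cube, we get $b\le M+d/4$ on $[-n^2,n^2]^{2d}$.

Let $W_*$ be the contribution to $W$ of the complement of this box. The free
walk gives that set probability at most $4de^{-n^3/4}$. Also
$E(1/Z^I)\le e^{\beta^2n/2}$ and $Ee^{-M}\le Ee^{-b(0)}\le e^{\beta^2n/2}$, by
Jensen's inequality. The Cauchy--Schwarz inequality gives
$E\sqrt{W_*}\le Ce^{\beta^2n/2-n^3/8}$. So $W_*\le e^{-n^2}\le e^M$ outside an
event of probability $e^{-n}$. This proves the first assertion, since
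$e^{d/4}+1\le e^d$.

We claim that
\begin{equation}\label{condvar}
E\big(\log W-f_\ell(0)\big)^2\le C\delta_\ell^2\log^2n .
\end{equation}
For the negative part, use $\log W\ge\int b\,d\nu$ and Lemma \ref{bridge}. For
the positive part, the same lemma and a union bound give
$E(M-f_\ell(0))_+^2\le C\delta_\ell^2\log^2n$. The event $\{\log W>M+d\}$
contributes at most $Cn^2e^{-n/2}$, by the Cauchy--Schwarz inequality, because
$EW\le e^{\beta^2n/2}$ and $|f_\ell(0)|\le Cn$.

The left side of (\ref{condvar}) bounds the mean conditional variance of
$\log Z_n$ given the environment outside $I$. Cover $\{1,\dots,n\}$ by at most
$2n/\ell$ intervals of length $\ell$. The Efron--Stein inequality gives
$\sigma_n^2\le C(n/\ell)\delta_\ell^2\log^2n$, which is (\ref{delta}).
\end{proof}

\section{A first result}

For an interval $I\subset\{1,\dots,n\}$ and $L\ge0$, let
$$\cD(I,L)=\big\{y\in(\R^d)^n:\ \#\{k\in I:|y_k|\le r_0\}\le L\big\}.$$
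Thus $S'-S\in\cD(I,L)$ means that the two polymers meet at most $L$ times
during $I$. They are not required to be far apart.

\begin{thm}\label{separation}
Let $I$ have $\ell$ elements, and let $\cD=\cD(I,L)$. For all $\eta\ge0$,
\begin{equation}\label{gap}
\bP\big(A_\cD\ge e^{-\eta}\big)\le\frac{C(\eta+L+\log n)\log^2n}{\ep_n\sqrt\ell}.
\end{equation}
In particular,
\begin{equation}\label{sep}
\bP(S'-S\in\cD)\le\frac{C(L+\log n)\log^2n}{\ep_n\sqrt\ell}.
\end{equation}
\end{thm}

\begin{proof}
We keep the notation of Section 2 and drop the index $\ell$. Put
$$q=n^{-20d},\qquad\lambda=\log(1/q),\qquad V=-\log(\ee A_\cD).$$
We begin by producing a large gap on a rare event. The reason for it is that
raising the free energy of two paths which avoid each other is twice as costly
as raising that of one.

\begin{prop}\label{rare}
If $\delta\ge\beta^2L+2d+10\lambda+1$, then $\bP(V>\delta)\ge q^2$.
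\end{prop}

\begin{proof}
Define $x>0$ by $1-\Phi(x)=q$, and let $s=f(x)$, so that $T(s)=q$. Write
$q_1=q^{3/2}/4$.

\emph{One path.} By convexity $f(x+1)\ge s+\delta$, so
$T(s+\delta)\ge1-\Phi(x+1)\ge q^{3/2}$. Since $\bP(-\log\ee>2\lambda)\le q^2$,
$$P(B>s+\delta-2\lambda)\ge2q_1 .$$
The variable $\nu\{z:b(z)>s+\delta-2\lambda\}$ lies in $[0,1]$ and has mean at
least $2q_1$. It is therefore at least $q_1$ with probability at least $q_1$. As
$q_1\ge q^2$,
\begin{equation}\label{one}
P(\log W\ge s+\delta-4\lambda)\ge q_1 .
\end{equation}

\emph{Two paths.} Let $W_2=W^2\,\bP(S'-S\in\cD\mid g)$. Then
$$W_2=\iint\ind_\cD(y'-y)\,e^{X(y,y')}\,m^I(dy)\,m^I(dy'),\qquad
X(y,y')=\beta\sum_{k\in I}\big(g(k,y_k)+g(k,y_k')\big).$$
Define $\tilde X$ by replacing $g(k,y_k')$ with $\tilde g(k,y'_k)$, where
$\tilde g$ is an independent copy of $g$ on $I$. Let $\tilde W$ and $\tilde M$ be
the analogues of $W$ and $M$ for $\tilde g$, with the same $m^I$.

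Since $\Gamma\ge0$, the covariance of $X$ is pointwise at least that of
$\tilde X$. Moreover $E\tilde X^2=2\beta^2\ell$, while
$EX^2\le2\beta^2(\ell+L)$ when $y'-y\in\cD$. Apply Kahane's inequality
conditionally on the environment outside $I$. For $\psi$ bounded, concave and
nondecreasing, it gives
\begin{equation}\label{kahane}
E\psi(W_2)\le E\psi\big(e^{\beta^2L}W\tilde W\big).
\end{equation}

If $t+t'>2s$, then $T(t)T(t')\le q^2$, because $T$ is log-concave and
decreasing. The variable $T(\hat B)$ is uniform on $[0,1]$. The product of two
independent uniform variables is at most $q^2$ with probability
$q^2(1+2\lambda)$. Since $\bP(\ee\le1)^2>1/3$, the sum of two independent copies
of $B$ exceeds $2s$ with probability at most $3q^2(1+2\lambda)$. By Proposition
\ref{window} and a union bound for $M+\tilde M$,
$$P\big(W\tilde W>e^{2s+2d}\big)\le2e^{-n}+3N^2q^2(1+2\lambda).$$
Take $\psi(t)=\min(1,te^{-h})$ in (\ref{kahane}), with
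$h=2s+2d+\beta^2L+2\lambda$. We obtain
\begin{equation}\label{two}
P(\log W_2\ge h)\le q^2+2e^{-n}+3N^2q^2(1+2\lambda)\le q_1/2,
\end{equation}
because $N^2q^2\le Cn^{-32d}$ and $q_1=n^{-30d}/4$.

By (\ref{one}) and (\ref{two}), with probability at least $q_1/2$,
$$\bE(\ee A_\cD\mid g)=W_2/W^2\le e^{-2\delta+\beta^2L+2d+10\lambda}
\le e^{-\delta-1}.$$
On this event, Markov's inequality gives $\bP(V>\delta\mid g)\ge1/2$. Hence
$\bP(V>\delta)\ge q_1/4\ge q^2$.
\end{proof}

In view of (\ref{delta}), the estimate (\ref{gap}) follows from
\begin{equation}\label{gap2}
\bP\big(A_\cD\ge e^{-\eta}\big)\le\frac{C(\eta+L+\log n)\log n}{\delta}.
\end{equation}
This is trivial if $\eta>\delta$, or if the hypothesis of Proposition
\ref{rare} fails. In the remaining case consider
$\Lambda(t)=-\log\bP(V>t)$, which is convex by Lemma \ref{logconcave}. We have
$\Lambda(\delta)\le2\lambda$. Since $V\ge-\log\ee$, we also have
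$\Lambda(-\log n)\le2e^{-n}$. Interpolating between these two points,
$$\bP(V\le\eta)\le\Lambda(\eta)\le2e^{-n}+2\lambda\,\frac{\eta+\log n}{\delta+\log n}.$$
On the other hand
$\bP(V\le\eta)\ge\bP(\ee\ge1)\,\bP(A_\cD\ge e^{-\eta})$. As
$\delta\le C\sqrt n$, this proves (\ref{gap2}).

Finally $\bP(S'-S\in\cD)=\bE A_\cD\le1/n+\bP(A_\cD\ge1/n)$, and
$\ep_n\le\beta$. This gives (\ref{sep}).
\end{proof}

\section{Extension to two environments}

We first prove the upper bound in (\ref{main}), for each time separately.

\begin{thm}\label{upper}
For all $d\ge1$, $\beta>0$, $k\le n$ and $\ep\in[0,1]$,
$$E\|\mu_k-\mu_k^\ep\|\le e^{C\sqrt{\log n}}\,\frac\ep{\ep_n}.$$
\end{thm}

\begin{proof}
We use a coupling of Doeblin's type. Let $Y=S'-S$. Given $g$, $S$ and $S'$, mark
the edges $\{j,j+1\}$, $1\le j<n$, independently with probabilities
$$\pi_j=\min\big(1,e^{-Y_j\cdot Y_{j+1}}\big).$$
Let $J\subset\{1,\dots,n\}$ be the largest interval which contains $k$ and no
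marked edge.

\begin{prop}\label{response}
We have $E\|\mu_k-\mu_k^\ep\|\le2\beta\ep\,\bE\sqrt{|J|}$.
\end{prop}

\begin{proof}
Exchange the parts of $S$ and $S'$ lying on one side of the edge $\{j,j+1\}$.
This leaves $H_g(S)+H_g(S')$ unchanged and adds $Y_j\cdot Y_{j+1}$ to
$Q(S)+Q(S')$. It does not change $\pi_i$ for $i\ne j$. The product of $\pi_j$
and the Gibbs density of the pair is the smaller of the densities before and
after the exchange, so it too is unchanged.

Consequently, exchanging the futures at the first marked edge after $k$, when
there is one, preserves the law of the marked pair given $g$. The same holds for
exchanging the pasts at the last marked edge before $k$. Both operations fix
$S_k$, $S_k'$ and $J$. Let $\mu_j^x$ be the Gibbs law of $S_j$ given $S_k=x$. We
deduce that, for almost all $x,x'$,
$$\|\mu_j^x-\mu_j^{x'}\|\le\bP(j\in J\mid g,S_k=x,S'_k=x').$$
Integrate in $x'$ with respect to $\mu_k$ and apply Minkowski's inequality:
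\begin{equation}\label{mink}
\Big(\sum_{j=1}^n\|\mu_j^x-\mu_j\|^2\Big)^{1/2}\le
\bE\big(\sqrt{|J|}\,\big|\,g,S_k=x\big).
\end{equation}

We now use the rotation argument of Maurey and Pisier \cite{Pis}. Let
$g_\alpha=g\cos\alpha+g'\sin\alpha$. The pair
$(g_\alpha,\partial_\alpha g_\alpha)$ has the law of $(g,g')$ for every
$\alpha$. If $u_\alpha$ is the Gibbs density of $S_k$ in $g_\alpha$, it follows
that
$$E\|\mu_k-\mu_k^\ep\|\le\frac{\arcsin\ep}2\,
E\int\big|\partial_\alpha u_\alpha(x)|_{\alpha=0}\big|\,dx .$$
Here
$$\partial_\alpha u_\alpha(x)|_{\alpha=0}
=\beta\,u_0(x)\sum_{j=1}^n\int g'(j,y)\,(\mu_j^x-\mu_j)(dy).$$
Given $g$, the last sum is a centred Gaussian variable with variance at most
$4\sum_j\|\mu_j^x-\mu_j\|^2$. We conclude by (\ref{mink}) and
$\arcsin\ep\le2\ep$.
\end{proof}

It remains to bound the length of $J$. For $1\le j<n$ let
$\Delta_j=2S_j-S_{j-1}-S_{j+1}$, and let $\mu^{(j)}$ be the law of $S_j$ under
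$m^{\{j\}}$. Translating the $j$-th point of the path by $v\in\R^d$, we find
$$\big\langle e^{-v\cdot\Delta_j}\big\rangle=e^{|v|^2}\,
\frac{\int e^{\beta g(j,x-v)}\mu^{(j)}(dx)}{\int e^{\beta g(j,x)}\mu^{(j)}(dx)}.$$
The measure $\mu^{(j)}$ is independent of $g(j,\cdot)$, so the quotient has mean
at most $e^{2\beta^2}$ by Jensen's inequality. Thus $\Delta_j$ has Gaussian
tails under $\bP$. For a suitable $K$, with probability at least $1-1/n$, all
the second differences of $S$ and $S'$ have norm at most $K\sqrt{\log n}$.

On this event, if $1<j<n$ and $|Y_j|\le r_0$, then
$$Y_j\cdot Y_{j-1}+Y_j\cdot Y_{j+1}\le2r_0^2+2r_0K\sqrt{\log n}.$$
One of the two edges at $j$ is therefore marked with probability at least
$$\kappa=e^{-r_0^2-r_0K\sqrt{\log n}}.$$
Put $L=2\kappa^{-1}\log n$.

Suppose that $|J|\ge2\ell+2$. Then one of the intervals
$I=\{k+1,\dots,k+\ell\}$ and $I=\{k-\ell,\dots,k-1\}$ lies in
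$\{2,\dots,n-1\}$ and touches no marked edge. If the second differences are
bounded as above and $Y\notin\cD(I,L)$, at least $L/2$ of the edges touching $I$
have marking probability at least $\kappa$. The conditional probability that
none is marked is then at most $e^{-\kappa L/2}=1/n$. Hence, by (\ref{sep}),
$$\bP(|J|\ge2\ell+2)\le\frac3n+\frac{CL\log^2n}{\ep_n\sqrt\ell}
\le\frac{CL\log^2n}{\ep_n\sqrt\ell}.$$
Summing over $\ell=1,2,4,\dots\le n$ gives
$$\bE\sqrt{|J|}\le2+\sum_\ell\sqrt{4\ell+2}\ \bP(|J|\ge2\ell+2)
\le\frac{CL\log^3n}{\ep_n}.$$
Together with Proposition \ref{response}, this proves the theorem.
\end{proof}

In the localized phase the estimate is sharp for every $\ep\le\ep_n$, up to the
factor $e^{C\sqrt{\log n}}$.

\begin{thm}\label{lower}
Assume (\ref{vsd}). For all $\ep\in[0,1]$,
$D_n(\ep)\ge c\min(1,\ep/\ep_n)$.
\end{thm}

\begin{proof}
We need to know that the unperturbed overlap is positive. On the lattice this
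was proved by Li, Sun, Wei and Zhang \cite{LSWZ}, and we follow their strategy.

\begin{prop}\label{overlap}
Under (\ref{vsd}), $\liminf_nR_n(0)>0$.
\end{prop}

\begin{proof}
We recall Lemma 2.2 of \cite{Mej}, an extension of an inequality of Carmona and
Hu \cite{CH}. For every probability measure $\mu$,
$$E\log\int e^{\beta g(k,x)}\mu(dx)\ge\frac{\beta^2}2
-\frac{e^{8\beta^2}-1}{16}\,\Gamma(\mu,\mu).$$
We apply it to $\mu^{(k)}$. By Jensen's inequality,
$$E\Big[e^{\beta g(k,x)+\beta g(k,y)}\Big(\int e^{\beta g(k,\cdot)}d\mu\Big)^{-2}\Big]
\ge e^{-\beta^2},$$
so that $E\Gamma(\mu^{(k)},\mu^{(k)})\le e^{\beta^2}E\Gamma(\mu_k,\mu_k)$.
Conditioning on the $k$-th increment of the walk, Jensen's inequality and shear
invariance give $E\log Z^{\{k\}}\ge E\log Z_{n-1}$. After averaging over $k$,
$$E\log Z_n-E\log Z_{n-1}\ge\beta^2/2-e^{9\beta^2}R_n(0).$$
Thus $\limsup_nR_n(0)\ge e^{-9\beta^2}(\beta^2/2-p(\beta))$ for every $\beta$.

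By Gaussian integration by parts, the convex function
$\beta\mapsto n^{-1}E\log Z_n$ has derivative $\beta(1-R_n(0))$. At each point
where $p$ is differentiable we obtain
$$1-p'(\beta)/\beta\ge e^{-9\beta^2}\big(\beta^2/2-p(\beta)\big).$$
Letting such points decrease to a given $\beta$, we get the same inequality for
the right derivative $p'_+(\beta)$. Convexity also gives
$\liminf_nR_n(0)\ge1-p'_+(\beta)/\beta$.
\end{proof}

Since $0\le\Gamma\le1$, we have
\begin{equation}\label{RD}
0\le R_n(0)-R_n(\ep)\le D_n(\ep).
\end{equation}
By (\ref{chatterjee}) and Proposition \ref{overlap}, there is a $K$ such that
$D_n(\sin\alpha)\ge c$ whenever $K\ep_n\le\alpha\le\pi/2$. The same bound holds
for $\pi/4\le\alpha\le\pi/2$. Indeed $R_n(1)\to0$, and the convexity of the
overlap in $\rho=\cos\alpha$ gives
$$R_n(0)-R_n(\sin\alpha)\ge(1-\cos\alpha)\big(R_n(0)-R_n(1)\big).$$
So $D_n(\sin\alpha)\ge c$ on $[\alpha_*,\pi/2]$, where
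$\alpha_*=\min(\pi/4,K\ep_n)$.

For $0<\alpha<\alpha_*$ let $j=\lceil\alpha_*/\alpha\rceil$, so that
$j\alpha\in[\alpha_*,\pi/2]$. The process $(g_\alpha)$ is stationary in
$\alpha$, and the triangle inequality gives
$$c\le D_n(\sin j\alpha)\le jD_n(\sin\alpha)\le\frac{2K\ep_n}\alpha D_n(\sin\alpha).$$
This completes the proof of Theorem \ref{lower}, and of (\ref{main}).
\end{proof}

\section{Return to the volume exponent}

\begin{thm}\label{volume}
Assume (\ref{vsd}) and let $a\ge0$. If $a<\frac32-2\xi$, then
$R_n(n^{-a})\to0$. If $a>\frac32-2\xi$, then
$$\liminf_nD_n(n^{-a})=0\qquad\text{and}\qquad\limsup_nR_n(n^{-a})>0.$$
In particular (\ref{exponent}) holds.
\end{thm}

\begin{proof}
Let $\chi=\limsup_n\log\sigma_n/\log n$. To express (\ref{main}) in terms of
$\xi$ we need the scaling relation $\chi=2\xi-1$. Conditional versions of it
for lattice models are due to Chatterjee \cite{Cha2} and to Auffinger and Damron
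\cite{AD}. In our setting it follows from Theorem \ref{separation}.

\begin{prop}
For all $d\ge1$ and $\beta>0$, $\chi=2\xi-1$.
\end{prop}

\begin{proof}
Let $w_n^2=\max_{k\le n,\,i\le d}\bE(S_k^i)^2$. By Corollary \ref{width} and the
properties of log-concave laws,
$$\bP\Big(\max_{k\le n}|S_k|>w_n/4\Big)\ge\frac12,\qquad
\bP\Big(\max_{k\le n}|S_k|>r\Big)\le\frac1n,$$
where $r=Kw_n\log n$ with $K$ large. Hence $\xi=\limsup_n\log w_n/\log n$. The
same corollary gives $n\le w_n^2\le Cn\sigma_n$, so $2\xi-1\le\chi$.

For the converse, let $\mathcal T=\{x:\max_k|x_k|\le r\}$, and let $y$ be the
straight path $y_k=(8rk/n,0,\dots,0)$. Write $Z_n^y$ and $\moy{\cdot}^y$ for the
partition function and the Gibbs measure in the environment
$g(k,\cdot+y_k)$. For $x\in\mathcal T$ we have $Q(x+y)\le Q(x)+40r^2/n$, and so
$$\moy{\ind_{\mathcal T+y}}\ge e^{-40r^2/n}\,\frac{Z_n^y}{Z_n}\,
\moy{\ind_{\mathcal T}}^y .$$
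Replacing $g(k,\cdot)$ by $g(k,y_k-\cdot)$ preserves $P$ and exchanges $Z_n$
with $Z_n^y$. Thus $P(Z_n^y\ge Z_n)\ge1/2$. With probability at least $1/2-4/n$
we therefore have both
$$\moy{\ind_{\mathcal T}}\ge\tfrac12\qquad\text{and}\qquad
\moy{\ind_{\mathcal T+y}}\ge\tfrac12e^{-40r^2/n}.$$
A path of $\mathcal T$ and a path of $\mathcal T+y$ are at distance more than
$2r>r_0$ throughout $I=\{k:n/2<k\le n\}$. It follows that
$$\bP\big(A_{\cD(I,0)}\ge e^{-40r^2/n-1}\big)\ge1/5 .$$
Comparing with (\ref{gap}), we get $\sigma_n\le Cn^{-1}w_n^2\log^4n$. Hence
$\chi\le2\xi-1$.
\end{proof}

We have shown that $\frac32-2\xi=\frac12-\chi$. If $a$ is smaller than this
number, then $n^a\ep_n\to0$, and $R_n(n^{-a})\to0$ by (\ref{chatterjee}). If $a$
is larger, then $n^a\ep_n$ exceeds a fixed positive power of $n$ along a
subsequence. Along it $D_n(n^{-a})\to0$ by Theorem \ref{upper}, and
$R_n(n^{-a})$ stays bounded away from $0$ by (\ref{RD}) and Proposition
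\ref{overlap}. Finally the set in (\ref{exponent}) contains $0$, because
$R_n(1)\to0$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ADS} D.~Ahlberg, M.~Deijfen, and M.~Sfragara.
From stability to chaos in last-passage percolation.
{\em Bull. Lond. Math. Soc.}, 56, 2024.

\bibitem{AD} A.~Auffinger and M.~Damron.
The scaling relation $\chi=2\xi-1$ for directed polymers in a random
environment. {\em ALEA}, 10, 2013.

\bibitem{BW} F.~Balabdaoui and J.~A. Wellner.
Chernoff's density is log-concave. {\em Bernoulli}, 20, 2014.

\bibitem{Bor} C.~Borell.
Convex measures on locally convex spaces. {\em Ark. Mat.}, 12, 1974.

\bibitem{CH} P.~Carmona and Y.~Hu.
On the partition function of a directed polymer in a Gaussian random
environment. {\em Probab. Theory Related Fields}, 124, 2002.

\bibitem{Cha2} S.~Chatterjee.
The universal relation between scaling exponents in first-passage percolation.
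{\em Ann. of Math.}, 177, 2013.

\bibitem{Cha} S.~Chatterjee.
{\em Superconcentration and Related Topics}. Springer, 2014.

\bibitem{Ehr} A.~Ehrhard.
Sym\'etrisation dans l'espace de Gauss. {\em Math. Scand.}, 53, 1983.

\bibitem{FV} M.~V. Feigel'man and V.~M. Vinokur.
Ground-state instability of a random system (comment).
{\em Phys. Rev. Lett.}, 61, 1988.

\bibitem{FH} D.~S. Fisher and D.~A. Huse.
Directed paths in a random potential. {\em Phys. Rev. B}, 43, 1991.

\bibitem{GH1} S.~Ganguly and A.~Hammond.
The geometry of near ground states in Gaussian polymer models.
{\em Electron. J. Probab.}, 28, 2023.

\bibitem{GH2} S.~Ganguly and A.~Hammond.
Stability and chaos in dynamical last passage percolation.
{\em Comm. Amer. Math. Soc.}, 4, 2024.

\bibitem{IS} J.~Z. Imbrie and T.~Spencer.
Diffusion of directed polymers in a random environment.
{\em J. Statist. Phys.}, 52, 1988.

\bibitem{Kah} J.-P. Kahane.
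Sur le chaos multiplicatif. {\em Ann. Sci. Math. Qu\'ebec}, 9, 1985.

\bibitem{KB} F.~Krzakala and J.-P. Bouchaud.
Disorder chaos in spin glasses. {\em Europhys. Lett.}, 72, 2005.

\bibitem{LSWZ} Z.~Li, R.~Sun, R.~Wei, and H.~Zhang.
Full-path overlap for directed polymers in strong disorder.
{\em Preprint}, arXiv:2612.47175, 2026.

\bibitem{Mej} O.~Mejane.
Upper bound of a volume exponent for directed polymers in a random environment.
{\em Ann. Inst. H. Poincar\'e Probab. Statist.}, 40, 2004.

\bibitem{Mez} M.~M\'ezard.
On the glassy nature of random directed polymers in two dimensions.
{\em J. Physique}, 51, 1990.

\bibitem{PV} G.~Paouris and P.~Valettas.
A Gaussian small deviation inequality for convex functions.
{\em Ann. Probab.}, 46, 2018.

\bibitem{Pet} M.~Petermann.
Superdiffusivity of directed polymers in random environment.
{\em Part of thesis}, 2000.

\bibitem{Pis} G.~Pisier.
Probabilistic methods in the geometry of Banach spaces.
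In {\em Probability and Analysis}, Lecture Notes in Math. 1206. Springer, 1986.

\bibitem{Piz} M.~S.~T. Piza.
Directed polymers in a random environment: some results on fluctuations.
{\em J. Statist. Phys.}, 89, 1997.

\bibitem{Pre} A.~Pr\'ekopa.
On logarithmic concave measures and functions.
{\em Acta Sci. Math. (Szeged)}, 34, 1973.

\bibitem{Zha} Y.-C. Zhang.
Ground state instability of a random system. {\em Phys. Rev. Lett.}, 59, 1987.

\end{thebibliography}

\end{document}
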